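\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assu}[thm]{Assumption}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\FE}{\mathfrak{E}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
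\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}

\title{Degeneration of Stable Sheaves of Arbitrary Rank\\ on Surfaces and Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a degeneration formula for stable sheaves of any positive rank and coprime degree, for degenerations into two smooth components whose intersection has ample normal bundle in one of them. For surfaces, this answers a question of Donaldson for every smooth connected double curve of nonzero self-intersection. For Calabi--Yau threefolds degenerating to a union with an anticanonically polarized Fano component, it gives the gluing formula for the holomorphic Casson invariant proposed by Donaldson and Thomas, as a pairing over a stack of sheaves on the K3 surface. This case includes the quintic. As an application, we express the invariants of a smoothing of a surface with a cone singularity through those of its resolution.
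\end{abstract}

\section{Introduction}

Suppose that a smooth projective variety $X$ degenerates to $X_0=Y_1\cup_D Y_2$, with $Y_1$, $Y_2$ and $D$ smooth. For surfaces, Donaldson \cite{Don} asked for a moduli theory of stable sheaves on $X_0$ which
\begin{enumerate}[label=\Roman*.]
\item has the same invariants as the moduli spaces of stable sheaves on $X$, and
\item can be assembled from moduli spaces attached to the two pairs $(Y_i,D)$.
\end{enumerate}
When $X$ is a Calabi--Yau threefold and $D$ a K3 surface, Donaldson and Thomas \cite{DT} made a more specific proposal. The count of stable sheaves on $X$ should be the intersection number of two Lagrangians, one for each $Y_i$, in a moduli space of sheaves on $D$.

In rank one both problems were solved by Li and Wu \cite{LW}. In higher rank, Kuhn \cite{Kuh} solved I and II for surfaces on which $D$ is a fiber of a fibration, so that its normal bundle is trivial. We treat the case in which the normal bundle $N$ of $D$ in $Y_2$ is ample. For surfaces, after ordering the components suitably, this only says that $D^2\neq 0$.

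\begin{assu}\label{assu}
Let $\CX\to B$ be a simple degeneration of relative dimension $d$ with central fiber $Y_1\cup_DY_2$ and with $N$ ample. We assume one of the following.
\begin{enumerate}[label=\alph*)]
\item $d=2$. In this case $A$ denotes any ample class on $Y_1$.
\item $d=3$, the bundle $\omega_{X_0}^{-1}$ has a section which does not vanish identically on $D$, and $\CX$ has a relative polarization whose restriction to $Y_2$ is numerically proportional to $D$. In this case $A$ denotes the restriction of the polarization to $Y_1$.
\end{enumerate}
There is a unique rational $a>0$ for which the class $H=A+aD$ on $Y_1$ is numerically trivial on $D$. It is nef and big. We fix $r>0$ and a line bundle $L$ on $\CX$ which are coprime, in the sense that
\begin{equation}\label{eq_coprime}
\tfrac{r'}{r}\,(L|_{Y_1}\cdot H^{d-1})\notin \Pic(Y_1)\cdot H^{d-1}\qquad\text{for }0<r'<r.
\end{equation}
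\end{assu}

The condition on the polarization in b) is automatic if $Y_2$ has Picard rank one.

We measure slopes on $D$ with respect to $N$, normalized so that $\mu(V\otimes N)=\mu(V)+1$. Fix $\beta\in\QQ$ such that $\beta\pm\frac12$ are not slopes of sheaves of rank at most $r$.

\begin{definition}[cf.\ Definitions \ref{def_adm} and \ref{def_moduli}]\label{def_intro}
A sheaf of rank $r$ on $D$ is \emph{narrow} if it is torsion-free and all its Harder--Narasimhan slopes lie in $(\beta-\frac12,\beta+\frac12)$. A sheaf on an expansion of $X_0$ or of $(Y_i,D)$ is \emph{admissible} if it is glued from torsion-free sheaves on the components and is narrow on every double divisor and on the boundary. It is \emph{stable} if its restriction to $Y_1$ is slope stable for $H$.
\end{definition}

Our first result answers I. The symbol $\nu$ denotes a numerical type. It amounts to $c_2$ for a surface, and to the Chern character for a threefold of Picard rank one.

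\begin{thm}[cf.\ Theorem \ref{thm_proper} and Proposition \ref{prop_qs}]\label{thm_A}
For each $\nu$, after shrinking $B$, there is a proper Deligne--Mumford stack $M(\nu)\to B$ with a virtual class that restricts to the virtual classes of its fibers. The central fiber $M_0(\nu)$ parametrizes stable admissible sheaves on minimal expansions of $X_0$. The fiber over $b\neq0$ is the moduli space of Gieseker-stable sheaves on $X_b$ of rank $r$, determinant $L$ and type $\nu$.
\end{thm}

The polarization of $X_b$ is the given one if $d=3$. If $d=2$, it is determined by $H$, as explained in \S\ref{subsec_stab}.

Let $M_1$ and $M_2$ be the corresponding stacks for $(Y_1,D)$ and $(Y_2,D)$. No stability condition is imposed in the definition of $M_2$. Restriction to the boundary gives morphisms $\ev_i:M_i\to\CW$ to a stack of narrow sheaves on $D$. Our second result answers II.

\begin{thm}[cf.\ Theorems \ref{thm_cycle} and \ref{thm_num}]\label{thm_B}
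The stack $M_1(\nu_1)$ is proper and $\ev_1$ has a virtual pullback. The stack $M_2(\nu_2)$ has a virtual class and is proper over $\CW$. Gluing gives finite morphisms $\Gamma:M_1(\nu_1)\times_{\CW}M_2(\nu_2)\to M_0(\nu_1+\nu_2)$, and
\[
[M_0(\nu)]^{\vir}=\sum_{\nu_1+\nu_2=\nu}\Gamma_*\ev_1^![M_2(\nu_2)]^{\vir}.
\]
\end{thm}

\begin{cor}\label{cor_CY}
If $d=3$ and $\omega_{\CX/B}$ is trivial, the Donaldson--Thomas invariants of a smooth fiber $X$ are
\[
\mathrm{DT}_X(r,L,\nu)=\sum_{\nu_1+\nu_2=\nu}\ \int_{M_1(\nu_1)}\ev_1^!\,\ev_{2*}[M_2(\nu_2)]^{\vir}.
\]
For the quintic, and for the other Calabi--Yau complete intersections in projective space, this applies to all Chern characters with $r>0$ and $\gcd(r,c_1)=1$.
\end{cor}

A component of $\CW$ which is a projective moduli space of stable sheaves on the K3 surface contributes the intersection number of two half-dimensional cycles, as predicted in \cite{DT}. The other components are Artin stacks, and the formula says what they contribute.

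For surfaces, $Y_1$ resolves the singularity obtained by contracting $D$, while $X$ replaces that singularity by $Y_2\setminus D$. We use Theorem \ref{thm_B} to compare the two.

\begin{thm}[cf.\ Theorem \ref{thm_trans}]\label{thm_C}
Let $d=2$. In every rank, the tautological invariants of $X$ with insertions from $H^*(X_0)$ are linear combinations of the tautological invariants of $Y_1$ with determinants $L(jD)$. The coefficients depend only on $(Y_2,D)$ and on the restriction of the data to $Y_2$.
\end{thm}

\paragraph{Background.}
There are two obstacles to a gluing formula. First, stability on $X_0$ cannot usually be checked on the components. This is why the spaces of Gieseker and Li \cite{GL}, which address I, do not give II. We avoid the problem by concentrating the polarization on $Y_1$.

Second, one has to control the restrictions to $D$. When $N$ is ample, a Hecke modification along $D$ raises the slope of the modified part by one, so in general these restrictions cannot be made semistable. Chen and Sun \cite{CS}, in their work on tangent cones of reflexive sheaves, observed that the slopes can be brought into an interval of length one. We fix such an interval and impose it on every double divisor. Separatedness then follows from the vanishing of $\Hom(V,V'\otimes N^{-k})$ for narrow $V,V'$ and $k>0$.

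The main work is the existence of limits (Proposition \ref{prop_bubble}). We contract $Y_2$ to a point and extract the bubbles one at a time by rescaling a presentation of the sheaf at that point. The process stops because of an energy inequality and a finiteness property of Hilbert functions. The choice of an optimal rescaling is modeled on Hironaka's characteristic polyhedra \cite{Hir} and on the semistable reduction theorem of \cite{AHH}. The picture of successive bubbles and cones is familiar from K\"ahler geometry \cite{Sun}.

\paragraph{Structure of the paper.}
Section 2 contains preliminary material. In \S3 we construct the moduli stacks and prove Theorem \ref{thm_A}. In \S4 we prove the degeneration formula and its applications.

\paragraph{Relation to other work.}
For $r=1$ our stacks are those of Li and Wu \cite{LW}, which Maulik and Ranganathan \cite{MR} extended to normal crossings. Once properness is known, our derivation of the gluing formula follows \cite{LW,Kuh}. Restriction of perfect complexes to an anticanonical divisor is Lagrangian by \cite{Cal}. Kryczka and Sheshmani \cite{KS} study the resulting intersections for degenerating Calabi--Yau threefolds, and Sheshmani \cite{She} obtains a gluing formula for two-dimensional sheaves under compactness hypotheses. Algebraic bubbles for families of rank two bundles near a smooth point are studied in \cite{Che}. Theorem \ref{thm_C} is a statement of the same kind as the blowup formula of \cite{KT} and the rational blowdown formula of \cite{FS}, for a curve of arbitrary genus and self-intersection.

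\paragraph{Further directions.}
We do not treat strictly semistable sheaves, double curves of square zero, or threefolds outside Assumption \ref{assu}. For a K3 surface, the classes $\ev_{2*}[M_2]^{\vir}$ live on stacks closely related to those underlying the cohomological Hall algebra of $D$. It would be interesting to compute them in these terms.

\paragraph{Notations and Conventions.}
\begin{itemize}
\item We work over $\CC$. Chow groups and (co)homology have rational coefficients.
\item $B$ is a smooth curve with an \'etale coordinate $b$ which vanishes at a single point $0$. We freely pass to \'etale neighborhoods of $0$.
\item A \emph{simple degeneration} is a flat projective morphism $\CX\to B$ with $\CX$ smooth, whose fibers $X_b$ are smooth and connected for $b\ne0$, and whose fiber $X_0$ is a reduced union of two smooth varieties meeting transversally along a connected divisor $D$.
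\item We put $\CN=\CO_{\CX}(-Y_2)$. It restricts to $\CO(-D)$ on $Y_1$, to $\CO(D)$ on $Y_2$ and to $N$ on $D$.
\item $R=\kappa[[t]]$ is a complete DVR with algebraically closed residue field and fraction field $K$. We replace it by finite extensions without changing notation.
\item The discriminant is $\Delta(E)=c_1(E)^2-2\rk(E)\ch_2(E)$. Twists by rational powers of line bundles are understood numerically.
\end{itemize}

\section{Preliminaries}

\subsection{Expansions}\label{subsec_exp}

Let $p:\Pi\to D$ be the $\PP^1$-bundle with disjoint sections $D_+$ and $D_-$ whose normal bundles are $N$ and $N^{-1}$. We call $\Pi$ a \emph{bubble}. We have $\CO(D_+-D_-)=p^*N$, and the complement of the two sections is the punctured cone $C^\circ=\Spec_D\bigoplus_{k\in\ZZ}N^k$. The expansions of $X_0$ are the chains
\[
X_0[n]=Y_1\cup_{D_0}\Pi_1\cup_{D_1}\dots\cup_{D_{n-1}}\Pi_n\cup_{D_n}Y_2,
\]
where $\Pi_i$ contains $D_{i-1}$ as $D_+$ and $D_i$ as $D_-$. We call $Y_1$ the outer end and $Y_2$ the inner end. Omitting $Y_2$ gives $Y_1[n]$, with boundary $D=D_n$. Omitting $Y_1$ gives $Y_2[n]$, with boundary $D=D_0$. In each case the automorphism group is $\Gm^n$.

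We recall the families of expansions of \cite{Li,ACFW} in coordinates. Let $P=\Spec_{\CX}\bigoplus_{k\in\ZZ}\CN^k$. The equations of $Y_2$ and $Y_1$ are functions $u$ and $v$ on $P$, of weights $-1$ and $1$, with $uv=b$. The morphism $(u,v):P\to B\times_{\AA^1}\AA^2$ is smooth. Its fibers are $X_b$ if $uv\ne0$, then $Y_1\setminus D$ if only $v$ vanishes, $Y_2\setminus D$ if only $u$ vanishes, and $C^\circ$ if both do.

A family of expansions is given locally by functions $\tau_0,\dots,\tau_n$ on the base with product $b$. Its chart around $D_i$ is obtained by pulling $P$ back to $\{xy=\tau_i\}$ along
\[
(u,v)=(\tau_0\cdots\tau_{i-1}\,x,\ y\,\tau_{i+1}\cdots\tau_n)
\]
and dividing by $\Gm$. Where $\tau_i=0$, the outer side of $D_i$ is $\{y=0\}$. Families of expansions of $(Y_1,D)$ and $(Y_2,D)$ are obtained by cutting along a divisor $D_i$ for which $\tau_i$ vanishes identically.

For $u_0,v_0\in R$ with $u_0v_0=b$, we write $P_{u_0,v_0}$ for the corresponding pullback of $P$. The loci $x\ne0$ and $y\ne0$ of each chart have this form. The $\Gm$-action identifies the generic fibers of $P_{u_0,v_0}$ and $P_{\tau u_0,v_0/\tau}$. Two families of expansions over $R$ with isomorphic generic fibers have a common refinement.

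To keep track of determinants, we attach an integer \emph{weight} $\ell_i$ to each $D_i$, including the boundary. Let $Z_i$ be the Cartier divisor in the universal family formed by the part inside $D_i$. Its equation is $x$ in the $i$-th chart and $\tau_i$ in the later ones. We put $L_\ell=L(\sum\ell_iZ_i)$, so that $L_\ell|_{D_i}\cong L\otimes N^{-\ell_i}$.

Let $\FE$, $\FE_1$, $\FE_2$ be the stacks of weighted expansions of $\CX/B$, $(Y_1,D)$, $(Y_2,D)$. They are \'etale over the usual stacks of expansions, hence smooth. The central fiber $\FE_0\subset\FE$ is the normal crossings divisor $\tau_0\cdots\tau_n=0$. Its normalization $\FE^\dagger$ parametrizes the choice of a double divisor. Cutting there identifies $\FE^\dagger$ with the locus in $\FE_1\times\FE_2$ where the boundary weights agree.

\subsection{Narrow and admissible sheaves}\label{subsec_narrow}

We use two elementary facts. First, let $Z$ be a reduced Cartier divisor in a normal scheme, and $E^\circ$ a torsion-free sheaf on its complement. The coherent extensions of $E^\circ$ without $Z$-torsion and with pure restriction to $Z$ correspond to choices of a lattice at each generic point of $Z$. The extension consists of the sections of $E^\circ$ which lie in the lattices. We call it the \emph{saturated} extension. Its formation commutes with flat pullback.

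Second, a sheaf on a smooth variety which has no $D$-torsion and whose restriction to $D$ is torsion-free is itself torsion-free near $D$. This follows by applying Nakayama's lemma to its torsion subsheaf.

For narrow sheaves $V$ and $V'$, comparing slopes gives
\begin{equation}\label{eq_van}
\Hom(V,V'\otimes N^{-k})=0\qquad(k>0).
\end{equation}
The next lemma is a form of the main theorem of \cite{CS}.

\begin{lem}\label{lem_CS}
Let $Y$ be a smooth variety containing $D$ as a divisor with normal bundle $N^{-1}$. Every torsion-free sheaf of rank $r$ on $Y\setminus D$ has a unique torsion-free extension $E$ for which $E|_D$ is narrow.
\end{lem}
\begin{proof}
Start with a saturated extension, and twist by a multiple of $D$ until $V=E|_D$ has $\mu_{\max}(V)<\beta+\frac12$. Suppose that the last Harder--Narasimhan quotient $V''=V/V'$ has slope less than $\beta-\frac12$. Replace $E$ by $\ker(E\to V'')$. The new restriction is an extension of $V'$ by $V''\otimes N$. It is torsion-free, it still has $\mu_{\max}<\beta+\frac12$, and its slope has increased by at least $1/r$. So the process stops at a narrow sheaf.

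Given two such extensions, let $k$ be minimal with $E\subset E'(kD)$. The induced map $E|_D\to E'|_D\otimes N^{-k}$ is nonzero, so $k\le0$ by \eqref{eq_van}. By symmetry $E=E'$.
\end{proof}

\begin{definition}\label{def_adm}
A sheaf on $X_0[n]$, $Y_1[n]$ or $Y_2[n]$ is \emph{admissible} if it is glued from torsion-free sheaves of rank $r$ on the components, along isomorphisms of their restrictions to the double divisors, and if its restrictions to $D_0,\dots,D_n$ are narrow. On $X_b$ with $b\ne0$, admissible means torsion-free of rank $r$. A bubble is \emph{trivial} if the sheaf on it is a pullback from $D$. The expansion is \emph{minimal} if no bubble is trivial.
\end{definition}

The gluing condition says that the sheaf is pure and, in each chart, flat over the node $xy=0$. A flat family with an admissible fiber is therefore flat over $\{xy=\tau_i\}$ near that fiber. It follows that admissibility is an open condition, that admissible families are perfect complexes, and that they pull back to admissible families on any refinement, with trivial new bubbles.

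\begin{lem}\label{lem_rigid}
A morphism of admissible sheaves which vanishes on $D_i$ vanishes on all components inside $D_i$.
\end{lem}
\begin{proof}
In the next component the normal bundle of $D_i$ is $N$. If the morphism vanished there to finite order $k>0$, its leading term would contradict \eqref{eq_van}. Now continue inwards.
\end{proof}

\subsection{The energy of a bubble}

For a sheaf $E$ on $\Pi$ we define
\[
e(E)=-\ch_2(E\otimes p^*N^{-\beta})\cdot(p^*N)^{d-2},\qquad \rho_E(k)=-\chi\bigl(E(-D_+)\otimes p^*N^k\bigr).
\]
Both vanish on pullbacks from $D$. The \emph{energy} $e$ takes values in a discrete subgroup of $\QQ$.

If $d=2$, let $g$ be the genus of $D$, let $\delta=\deg N$, and put $k_0=\frac12-\beta+\frac{g-1}{\delta}$. If $d=3$, put $\vartheta(V)=-\ch_2(V\otimes N^{-\beta})$. For torsion-free $E$ we have
\begin{equation}\label{eq_energy}
e(E)=\rho_E(k_0)\quad(d=2),\qquad e(E)=\vartheta(E|_{D_+})-\vartheta(E|_{D_-})\quad(d=3).
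\end{equation}
The first identity is checked on $\CO_{\mathrm{pt}}$ and $\CO_{D_-}$, which generate numerical $K$-theory modulo pullbacks. The second follows from $p^*N=\CO(D_+-D_-)$.

\begin{lem}\label{lem_energy}
Let $E$ be torsion-free on $\Pi$ with $V=E|_{D_+}$ narrow. Then $e(E)\ge0$. If $e(E)=0$, the following hold.
\begin{enumerate}[label=\roman*)]
\item $E^{\vee\vee}\cong p^*(V^{\vee\vee})$. If $d=2$, then $E\cong p^*V$.
\item $\rho_E$ is a non-negative constant, and it is zero only if $E\cong p^*V$.
\end{enumerate}
\end{lem}
\begin{proof}
Recall that a sheaf $F$ is a pullback if and only if $Rp_*F(-D_+)=0$.

Suppose that $d=2$. Let $E_{\ge j}\subset E$ be the saturated subsheaves which induce the Harder--Narasimhan filtration on the generic fiber of $p$. Write $E_{\ge j}/E_{\ge j+1}=F_j(jD_-)$, where $F_j$ is torsion-free of rank $r_j$ and trivial on the generic fiber. Then
\[
\ch_2(F_j)=\chi(F_j(-D_+))=-\operatorname{length}R^1p_*F_j(-D_+)\le0,
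\]
with equality only for pullbacks. Setting $a_j=c_1(F_j)\cdot D_+-r_j\beta\delta$, we compute
\[
e(E)=\sum_j\Bigl(-\ch_2(F_j)-ja_j+\frac\delta2\,r_jj^2\Bigr).
\]
The restriction of $E_{\ge k}$ to $D_+$ is a subsheaf of $V$, and that of $E/E_{\ge1-k}$ is a quotient of $V$. Since $V$ is narrow,
\[
\sum_{j\ge k}a_j\le\frac\delta2\sum_{j\ge k}r_j,\qquad -\sum_{j\le-k}a_j\le\frac\delta2\sum_{j\le-k}r_j,
\]
and each inequality is strict unless its right side is zero. Summing over $k\ge1$ gives $\sum ja_j\le\frac\delta2\sum|j|r_j$. Hence $e(E)\ge0$, and equality forces $E=F_0$ to be a pullback.

Suppose that $d=3$. Let $C\in|N^m|$ be general, with $m\gg0$. By the Mehta--Ramanathan theorem \cite[\S7.2]{HL}, the sheaf $V|_C$ is narrow. The restriction of $E$ to $p^{-1}(C)$ is torsion-free of energy $m\,e(E)$, so $e(E)\ge0$.

If $e(E)=0$, then $E$ is locally free and fiberwise trivial over a neighborhood of $C$. The complement of this neighborhood is finite, which proves i). Let $T=E^{\vee\vee}/E$, a sheaf supported on finitely many fibers. As $T$ is a quotient of a pullback, $R^1p_*T(-D_+)=0$. Thus $\rho_E=\operatorname{length}p_*T(-D_+)$. If this vanishes, then $Rp_*E(-D_+)=0$.
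\end{proof}

\subsection{Stability for a nef and big class}\label{subsec_stab}

Since $H$ is numerically trivial on $D$, the degree $\deg_HF=c_1(F)\cdot H^{d-1}$ is defined for sheaves on $Y_1\setminus D$. It is positive on nonzero effective divisors there.

\begin{lem}\label{lem_h}
There is a $\QQ$-line bundle $h$ on $\CX$, nef and big on the generic fiber, with the following property. If $R$ dominates $\CO_{B,0}$ and $F$ is an $R$-flat sheaf on $\CX_R\setminus Y_2$, then
\[
c_1(F_K)\cdot h^{d-1}=\deg_H(F|_{Y_1\setminus D}).
\]
\end{lem}
\begin{proof}
If $d=3$, add $aY_2$ to the given polarization. The result restricts to $H$ on $Y_1$ and is numerically trivial on $Y_2$.

Let $d=2$, and let $X$ be the geometric generic fiber. A line bundle on $X$ extends to a family of expansions with regular total space. Adding rational multiples of the $Z_i$, we make its degree zero on each $D_i$. It is then numerically trivial on the bubbles. Restriction to $Y_1$ and $Y_2$ therefore gives a map, invariant under local monodromy and preserving intersection numbers, from $\Pic(X)_\QQ$ to
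\[
\{\xi\in\NS(Y_1)_\QQ:\xi\cdot D=0\}\oplus\{\xi\in\NS(Y_2)_\QQ:\xi\cdot D=0\}.
\]
By the Hodge index theorem the target is nondegenerate with exactly one positive direction. The image contains a vector of positive square. So it is a copy of $\NS(X)_\QQ$, and its orthogonal complement is negative definite. Let $h$ be the orthogonal projection of $(H,0)$ to it. Then the degree formula holds, it shows that $h$ is nef, and $h^2\ge H^2>0$.
\end{proof}

In the next lemma $Y$ is a smooth projective variety of dimension $d\in\{2,3\}$. We fix rational classes $A_0$, nef and big, and $A_1$, ample, and put $A_s=(1-s)A_0+sA_1$. For a torsion-free sheaf $E$ of rank $r$, let
\[
m(s)=\sup_{0\ne F\subset E}\xi_F\cdot A_s^{d-1},\qquad\text{where }\ \xi_F=\frac{c_1(F)}{\rk F}-\frac{c_1(E)}r.
\]

\begin{lem}\label{lem_lip}
There is a constant $C$, depending only on $r,A_0,A_1$, such that
\begin{enumerate}[label=\roman*)]
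\item $\Delta(E)\cdot A_s^{d-2}\ge-C\,m(s)^2$ for $s\in[0,1]$;
\item if $c>0$ and $\Delta(E)\cdot A_s^{d-2}\le c^2$ for $s=0,1$, then $\log(c+m(s))$ is $C$-Lipschitz on $[0,1]$.
\end{enumerate}
\end{lem}
\begin{proof}
As a supremum of polynomials, $m$ is lower semicontinuous. The mixed degrees $\xi_F\cdot A_0^iA_1^{d-1-i}$ are bounded above independently of $F$. Writing a class near $A_s$ as a convex combination of $A_s$ with $A_0$ or $A_1$, we see that $m$ is also upper semicontinuous. So it suffices to consider $s>0$.

Let $F_i$ be the Harder--Narasimhan factors for $A_s$, of ranks $r_i$, and put $\xi_i=\xi_{F_i}$. Then $|\xi_i\cdot A_s^{d-1}|\le r\,m(s)$. The form $\xi^2\cdot A_s^{d-2}$ is negative definite on the orthogonal complement of $A_s$. Let $\|\xi\|_s$ be the resulting norm of the projection of $\xi$ to that complement. Bogomolov's inequality for the $F_i$, which holds for real ample classes by \cite{BS}, gives
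\[
\frac1r\,\Delta(E)\cdot A_s^{d-2}\ \ge\ -\sum r_i\,\xi_i^2\cdot A_s^{d-2}\ =\ \sum r_i\Bigl(\|\xi_i\|_s^2-\frac{(\xi_i\cdot A_s^{d-1})^2}{A_s^d}\Bigr).
\]
As $A_s^d$ is bounded away from zero, this proves i). In the situation of ii) it also bounds $\|\xi_1\|_s$ by a constant times $c+m(s)$.

The polynomial $s'\mapsto\xi_1\cdot A_{s'}^{d-1}$ touches $m$ from below at $s$. Its derivative there is $(d-1)\,\xi_1\cdot(A_1-A_0)\cdot A_s^{d-2}$. Since $\|A_1-A_0\|_s$ is bounded, the Cauchy--Schwarz inequality bounds the absolute value of this derivative by $C(c+m(s))$. Finally, a continuous function which is touched from below at every interior point by a smooth function with derivative in $[-C,C]$ is $C$-Lipschitz.
\end{proof}

\begin{cor}\label{cor_bdd}
Consider a set of torsion-free sheaves of rank $r$ for which $c_1$ takes finitely many values, and for which $m(0)$, $\Delta\cdot A_0^{d-2}$ and $\Delta\cdot A_1^{d-2}$ are bounded above.
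\begin{enumerate}[label=\roman*)]
\item The number $\Delta\cdot A_1^{d-2}$ is bounded below and $\chi$ is bounded above. If $\chi$ is also bounded below, the set is bounded.
\item Suppose that $\chi$ is bounded below and that the analogue of \eqref{eq_coprime} holds for $A_0$. Then for all small $s>0$, the conditions of $A_0$-stability, $A_s$-stability and $A_s$-semistability agree on this set.
\end{enumerate}
\end{cor}
\begin{proof}
By Lemma \ref{lem_lip}, $m(1)$ is bounded above and $\Delta\cdot A_1^{d-2}$ is bounded below. Torsion-free sheaves of fixed rank and degree, with $\mu_{\max}$ bounded above and the remaining coefficients of the Hilbert polynomial bounded below, form a bounded family \cite[Theorem 4.4]{Lan}. This gives i).

If $m(s)=0$, then $m(0)\le c(e^{Cs}-1)$. For small $s$ this forces $m(0)=0$, and hence $A_0$-stability. Conversely, $A_0$-stability gives a uniform negative upper bound for $\xi_F\cdot A_0^{d-1}$ when $\rk F<r$. The mixed degrees are uniformly bounded above on a bounded family, so $A_s$-stability follows for small $s$.
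\end{proof}

If $d=3$, we polarize $X_b$ by $h$, which is the given polarization. If $d=2$, we fix $c_2$ and use a small ample perturbation of $h$ as in Corollary \ref{cor_bdd}. By \eqref{eq_coprime} and Lemma \ref{lem_h}, Gieseker semistability on the generic fiber is then the same as slope stability for $h$. After shrinking $B$, no fiber $X_b$ with $b\neq0$ carries strictly semistable sheaves with the given invariants.

Lemma \ref{lem_lip} i) on $D$ and the Hodge index theorem also show that, for $d=3$, the function $\vartheta$ is bounded below on narrow sheaves.

\subsection{Contracting the inner component}

We need coordinates near $Y_2$ in which the insertion of a bubble is a weighted rescaling. Below, $f=(f_i)$ and $z=(z_i)$ are finite tuples, $z_i$ has weight $w_i>0$, and $u^wz$ stands for $(u^{w_i}z_i)$.

\begin{lem}\label{lem_contract}
There are weights $w_i$, a closed subscheme $\CU\subset\CX\times_B\Spec\CC[[b,f]]$ and sections $z_i$ of $\CN^{w_i}$ on $\CU$ with $f=u^wz$, such that the following hold.
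\begin{enumerate}[label=\roman*)]
\item The map $\CU\to\CX$ is flat. It identifies the completion of $\CU$ along its closed fiber with the completion of $\CX$ along $Y_2$.
\item Let $\widehat P=P\times_{\CX}\CU$. The equivariant morphism
\[
\widehat P\longrightarrow\AA:=\Spec\CC[[b,f]][u,v,z]/(uv-b,\ f-u^wz)
\]
is a closed immersion over an invariant open subset $\Omega\subset\AA\setminus\{v=z=0\}$ which contains $\{v=0,\ z\ne0\}$.
\item Over $\CC[[b]]$ there is a birational morphism from $\CX$ to a normal proper algebraic space $\overline{\CX}$ which contracts $Y_2$ to a point and is an isomorphism near $Y_1\setminus D$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\widehat\CX$, $\widehat X_0$, $\widehat Y_1$ be the completions along $Y_2$, and consider
\[
0\to\CN^{k-1}\xrightarrow{\ v\ }\CN^k\to\CN^k|_{\widehat Y_1}\to0 .
\]
The last sheaf has a complete filtration with graded pieces $N^j$, $j\ge k$. Its $H^1$ is therefore finite-dimensional. For $k\gg0$ this $H^1$ vanishes, and the sections of the sheaf surject onto $H^0(N^k)$.

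Put $T_k=H^1(\widehat\CX,\CN^k)$. This module is $b$-adically separated, and $T_k/bT_k\subset H^1(\widehat X_0,\CN^k)$ is finite-dimensional. Hence $T_k$ is finite over $\CC[[b]]$. The maps $T_{k-1}\to T_k$ are eventually surjective, so they are eventually bijective. Thus every section of $N^k$ lifts to $\widehat\CX$ for $k\gg0$.

Let the $z_i$ lift bases of $H^0(N^k)$ and $H^0(N^{k+1})$ for some large $k$. They embed $C^\circ$ as a closed subscheme of $\{z\neq0\}$. The functions $b$ and $f_i=u^{w_i}z_i$ generate an ideal of definition of $\widehat\CX$. By Grothendieck's existence theorem, the graph of $f$ is the completion of a closed subscheme $\CU$ as in i).

Over $\AA\setminus\{v=z=0\}$ the morphism in ii) is proper, because modulo $\Gm$ both sides are proper over $\CC[[b,f]]$. It is a closed immersion on the fibers over $u=v=0$, hence over a neighborhood of that locus. Modulo $\Gm$, every point with $v=0$ and $z\ne0$ specializes to that locus. This proves ii).

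In particular, the Stein factorization $\CU\to\Spec O$ is an isomorphism outside a closed subscheme which meets $b=0$ only in the closed point, and which is therefore finite over $\CC[[b]]$. The infinitesimal neighborhoods of its preimage are proper over $\CC[[b]]$. By i) they are the infinitesimal neighborhoods of a closed subscheme of $\CX_{\CC[[b]]}$. We have thus obtained a formal modification of the completion of $\CX_{\CC[[b]]}$ along that subscheme. By Artin's theorem \cite[Theorem 3.1]{Art}, every such formal contraction is induced by a contraction of algebraic spaces. This proves iii).
\end{proof}

\section{Moduli spaces of admissible sheaves}

\subsection{The moduli stacks}

The \emph{type} of a sheaf $E$ on $X_b$, $X_0[n]$ or $Y_1[n]$ is the function $\nu(F)=\chi(E\otimes F)$ on $K(\CX)$. On $Y_2[n]$ we use $\nu(F)=\chi(E(-D)\otimes F)$ instead. Types are locally constant in families and add up under gluing.

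\begin{definition}\label{def_moduli}
Consider flat families of admissible sheaves on minimal weighted expansions whose determinant is isomorphic to $L_\ell$ locally on the base. We let
\begin{enumerate}[label=\roman*)]
\item $M$ be the stack of such families for $\CX/B$ whose fibers are stable,
\item $M_1$ be the stack of such families for $(Y_1,D)$ whose fibers are stable,
\item $M_2$ be the stack of all such families for $(Y_2,D)$.
\end{enumerate}
Stability is understood as in Definition \ref{def_intro}, and on $X_b$ as in \S\ref{subsec_stab}. Let $\CW=\coprod_j\CW_j$, where $\CW_j$ is the stack of narrow sheaves with determinant $L\otimes N^{-j}$. All four stacks are rigidified along the scalar automorphisms. We write $M(\nu)$ and $M_i(\nu)$ for the loci of type $\nu$.
\end{definition}

Only finitely many $\CW_j$ are nonempty.

\begin{prop}\label{prop_alg}
These stacks are algebraic and locally of finite type. The stacks $M(\nu)$ and $M_1(\nu)$, and the morphism $\ev_2:M_2\to\CW$, are Deligne--Mumford.
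\end{prop}
\begin{proof}
For the first claim we must show that stability and minimality are open conditions on admissible families. Stratify the base by the number of double divisors. On each stratum, stability is open by Corollary \ref{cor_bdd} ii). Triviality of a bubble is the numerical condition $e=\rho=0$, by Lemma \ref{lem_energy}. Both loci are thus constructible, and it remains to check that they are stable under generization.

A destabilizing subsheaf of the generic fiber specializes to a subsheaf on $Y_1\setminus D$ of the same rank and degree, by Lemma \ref{lem_h}. If a bubble specializes to a chain, then $e$ and $\rho$ are the sums of their values on the members of the chain. By Lemma \ref{lem_energy}, the bubble is therefore trivial if and only if all members of the chain are trivial.

For the second claim we show that automorphism groups are finite. An $H$-stable sheaf is simple. So it suffices to consider automorphisms of an expansion with a sheaf $E$ which are the identity on $E|_{Y_1}$, or on $E|_D$ in the case of $\ev_2$. By Lemma \ref{lem_rigid} they form a subgroup of $\Gm^n$.

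If this group is infinite, it contains a copy of $\Gm$. Let $\Pi$ be the outermost bubble which this copy moves. By Lemma \ref{lem_rigid}, it acts trivially on $V=E|_{D_+}$. On $\Pi\setminus D_-=\Spec_D\bigoplus_{j\ge0}N^{-j}$, the sheaf $E$ is then a graded module without $D_+$-torsion which is generated in degree zero. Hence it is $p^*V$. By Lemma \ref{lem_CS} the bubble is trivial, contradicting minimality.
\end{proof}

\subsection{Boundedness}

\begin{prop}\label{prop_bdd}
The stacks $M(\nu)$ and $M_1(\nu)$, and the morphism $M_2(\nu)\to\CW$, are of finite type. If $d=2$, it suffices to bound $\nu(\CN^{k_0})$ from below instead of fixing $\nu$.
\end{prop}
\begin{proof}
Over $b\ne0$ this is classical. Otherwise, write $E_{\rm out},E_1,\dots,E_n,E_{\rm in}$ for the restrictions of $E$ to $Y_1$, the bubbles and $Y_2$, and put $V_i=E|_{D_i}$. It is enough to bound $n$ and these restrictions. As the $V_i$ are narrow, the weights lie in a finite set, and so do all the first Chern classes.

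We apply \S\ref{subsec_stab} with $(A_0,A_1)=(H,A)$ on $Y_1$ and with $(D_+,2D_+-D_-)$ on $\Pi$. On $Y_2$ we take $A_0=D$, and we take $A_1=D$ if $d=3$ and any ample class if $d=2$. In each case $m(0)$ is bounded. On $Y_1$ this is stability. On the other components, a saturated subsheaf restricts to a subsheaf of a narrow sheaf on the divisor $A_0$. Omitting the terms of absent components, we have
\begin{equation}\label{eq_total}
\nu(\CN^k)=\chi(E_{\rm out}\otimes\CN^k)-\sum_i\rho_{E_i}(k)+\chi(E_{\rm in}(-D)\otimes\CN^k).
\end{equation}

Let $d=2$ and take $k=k_0$. The first and last terms are bounded above by Lemma \ref{lem_lip} i). Each $\rho_{E_i}(k_0)=e(E_i)$ is at least a fixed positive number, by minimality. So $n$ and all the terms are bounded, and Corollary \ref{cor_bdd} applies.

Let $d=3$. We first bound $\Delta(V_0)$ from above. For $M_2$ there is nothing to prove, since we may work over a quasi-compact open subset of $\CW$. In the other cases, $h$ is numerically trivial on all components except $Y_1$, so the values of $\nu$ on powers of $h$ bound $\Delta(E_{\rm out})\cdot H$. Since $\Delta(V_0)$ is bounded below, the number
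\[
\Delta(E_{\rm out})\cdot A=\Delta(E_{\rm out})\cdot H-a\,\Delta(V_0)
\]
is bounded above. By Corollary \ref{cor_bdd} it is then bounded below, which bounds $\Delta(V_0)$.

By \eqref{eq_energy} and Lemma \ref{lem_energy}, the sequence $\vartheta(V_i)$ is non-increasing, and it is bounded below. Hence all $\Delta(V_i)$ are bounded, and so is the number of bubbles of positive energy. Corollary \ref{cor_bdd} now bounds every term of \eqref{eq_total} from above, for $k=0$. Each bubble of energy zero contributes at most $-1$. Thus $n$ is bounded, every term is bounded below, and Corollary \ref{cor_bdd} finishes the proof.
\end{proof}

\subsection{Extracting the bubbles}

We begin with a flatness criterion which involves only the outer side of a node.

\begin{lem}\label{lem_flat}
Let $O$ be $R[x,y]/(xy-\tau)$ with $0\ne\tau\in tR$, or $R[x]$, in which case we put $y=0$. Let $Q$ be a finite module over a Noetherian $O$-algebra. Suppose that $Q[1/x]$ has no $t$-torsion and that $Q/(t,y)Q$ has no $x$-torsion. Then $Q$ is flat over $O$ at all points over $\mathfrak m=(x,y,t)$.
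\end{lem}
\begin{proof}
Localize at such a point, and put $I_n=O\cap t^nO[1/x]$. Then $I_1=(t,y)$, the ring $O/I_1$ is a DVR with uniformizer $x$, and $I_n/I_{n+1}$ is free over it. The map
\[
(I_n/I_{n+1})\otimes Q/I_1Q\to Q/I_{n+1}Q
\]
is injective after inverting $x$, and its source has no $x$-torsion. So it is injective. By induction $Q/I_nQ$ is flat over $O/I_n$ for all $n$. Every power of $\mathfrak m$ contains some $I_n$, so the local criterion for flatness applies.
\end{proof}

Let $u_0,v_0\in R$ with $u_0v_0=b$ and $v_0\in tR$. The special fiber of $P_{u_0,v_0}$ is $Y\setminus D$, where $Y=Y_1$, or $Y=\Pi\setminus D_+$ and $D=D_-$. If $v_0=0$, the generic fiber has the same form. In that case we add the divisor $D_K$ to it and call this divisor the inner boundary.

\begin{prop}\label{prop_bubble}
Let $E_K$ be a torsion-free sheaf of rank $r$ on this generic fiber, narrow on the inner boundary if $v_0=0$. Fix a lattice at the generic point of the special fiber of $P_{u_0,v_0}$. After a finite extension of $R$, one can continue $P_{u_0,v_0}$ inwards by a finite chain of components, and choose lattices on them, with the following properties. The chain ends in $Y_2$ if $v_0\ne0$, and in the closure of the inner boundary if $v_0=0$. The saturated extension of $E_K$ is admissible along all the new double divisors and along the inner boundary.
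\end{prop}

\begin{proof}
We base change the objects of Lemma \ref{lem_contract} from $\CC[[b,f]]$ to $R[[f]]$. Let $S=\kappa[z]$, graded by the weights $w_i$.

\paragraph{Step 1: A filtered module.}
The pair $(u_0,v_0)$ defines a map $\Spec R[[z]]\to\AA$ with $f=u_0^wz$. The pullback of $\widehat P$ is flat over $P_{u_0,v_0}$, and over $\Omega$ it is a closed subscheme of $\Spec R[[z]]$. The saturated extension of $E_K$ therefore gives a coherent sheaf on the preimage of $\Omega$. This preimage contains the whole special fiber except for the origin.

Extend this sheaf to a finite $R$-flat $R[[z]]$-module $Q$ such that $\bar Q=Q/tQ$ has no nonzero submodule of finite length. To do so, choose a coherent extension without new associated points and take its sections on the punctured spectrum.

By Lemma \ref{lem_CS}, the special fiber of our sheaf has a unique extension $\bar E$ to $Y$ with $V=\bar E|_D$ narrow. Let $F^k\bar Q$ consist of the elements which are sections of $\bar E(-kD)$, and put $G=\gr\,\bar Q$. Since $d\ge2$, the module $\bar Q$ has finite colength in its module of sections on the punctured spectrum. Together with Serre vanishing for the relatively ample bundle $\CO(-D)$, this shows that the Rees module $\bigoplus F^k\bar Q$ is finitely generated, that its associated sheaf is $\bar E$, and that
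\begin{equation}\label{eq_G}
G\subset\Gamma_*(V):=\bigoplus_kH^0(V\otimes N^k)
\end{equation}
is a graded $S$-submodule of finite colength.

\paragraph{Step 2: The scale of a presentation.}
Choose a graded presentation matrix $\varphi_\gr$ of $G$, with generators in degrees $d_\alpha$ and relations in degrees $d'_\gamma$. Lift it to a strict filtered presentation of $\bar Q$. Using flatness, lift that to a presentation $\varphi$ of $Q$. Write $\varphi=\sum_j\varphi_j$, where the $(\alpha,\gamma)$ entry of $\varphi_j$ is a homogeneous polynomial over $R$ of degree $d'_\gamma-d_\alpha+j$.

Then $\varphi_0\equiv\varphi_\gr$ and $\varphi_j\equiv0$ modulo $t$ for $j<0$. Also $\varphi_j=0$ for $j<-J$, where $J>0$ depends only on $\varphi_\gr$. Define
\[
s(\varphi)=\min_{j<0}\frac{\val(\varphi_j)}{|j|}\ \in\ \frac1{J!}\,\ZZ_{>0}\cup\{\infty\}.
\]

\paragraph{Step 3: The next component.}
Let $\tau\ne0$, in a finite extension of $R$, satisfy $0<\val\tau\le\min(s(\varphi),\val v_0)$. Consider the graded ring
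\[
R[[z]][x,y,\zeta]/(xy-\tau,\ z-x^w\zeta),
\]
and map its spectrum to $\AA$ by $(u_0x,\ yv_0/\tau,\ \zeta)$. Modulo $\Gm$, the pullback of $\widehat P$ is flat over the chart of a new double divisor with parameter $\tau$. The two have the same completion along the new component $\{x=t=0\}$. So we may choose the new lattice, and check admissibility, on this pullback.

The matrix with entries $x^{d_\alpha-d'_\gamma}\varphi_{\alpha\gamma}(z)$ equals
\[
\varphi^\sharp=\sum_{j\ge0}x^j\varphi_j(\zeta)+\sum_{j<0}y^{-j}\,\tau^j\varphi_j(\zeta).
\]
It is regular by the choice of $\tau$. Let $Q^\sharp$ be its cokernel. Where $x\ne0$, this module is the pullback of $Q$. Modulo $(t,y)$ it is the Rees module of $\bar Q$. By Lemma \ref{lem_flat}, it is flat over $R[x,y]/(xy-\tau)$ along $x=y=t=0$.

In particular $Q^\sharp$ has no $t$-torsion there. Near the points with $\zeta\ne0$ it is therefore a sheaf on the pullback of $\widehat P$ which extends $E_K$. It is flat over the node and restricts to $V$ on the double divisor. Its special fiber is thus pure near that divisor. We give the new component the lattice defined by $Q^\sharp$. The saturated extension then agrees with $Q^\sharp$ near the double divisor, and is admissible there.

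If $v_0\ne0$ and $s(\varphi)\ge\val v_0$, we take $\tau=v_0$. The new component is $Y_2$, and we are done.

If $v_0=0$ and $s(\varphi)=\infty$, we use the same matrix over $R[[z]][x,\zeta]/(z-x^w\zeta)$. By Lemma \ref{lem_flat} it defines an extension across $D_R=\{x=0\}$ whose restriction to $D_R$ is flat, with special fiber $V$. The generic fiber of this restriction is narrow. The uniqueness argument of Lemma \ref{lem_CS}, which takes place near $D_K$, shows that the extension agrees with $E_K$ over $K$. Again we are done.

Now suppose that $\val\tau<\val v_0$, so that the new component is a bubble. The group $\Gm$ contracts $\{x=t=0\}=\Spec\kappa[y,\zeta]$ to the origin. Hence $Q^\sharp$ has no $t$-torsion along this whole locus, and $Q^\sharp/(x,t)$ has no $y$-torsion. Set $y=1$ and rename $\zeta$ as $z$. We obtain an $S$-module
\[
Q^\flat=\operatorname{coker}\varphi^\flat,\qquad\varphi^\flat=\varphi_\gr+\sum_{j<0}c_j,
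\]
where $c_j$ is the reduction of $\tau^j\varphi_j$. It has an increasing filtration $F_\bullet$ with Rees module $Q^\sharp/(x,t)$, and so $\gr\,Q^\flat=G$.

As $G$ is pure, so is $Q^\flat$. Away from the origin, $Q^\flat$ is thus the sheaf on $C^\circ\subset\Pi$ defined by the new lattice. By \eqref{eq_G}, the filtration $F_\bullet$ is given by pole order along $D_+$. The completion $Q'$ of $Q^\sharp/(y-1)$ at the origin is a module as in Step 1 for the pair $(\tau u_0,v_0/\tau)$. Its special fiber is the completion of $Q^\flat$.

\paragraph{Step 4: Improving the presentation.}
Suppose that $s=s(\varphi)<\val v_0$, and take $\tau=t^s$. Say that $Q^\flat$ \emph{splits} if there is a filtered $S$-linear isomorphism $Q^\flat\cong G$ inducing the identity of $G$. We claim that in this case $Q$ has a presentation $\varphi'$ over $R$, with the same reduction as $\varphi$, such that $s(\varphi')>s$.

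Lifting the splitting to generators and relations gives matrices $g=1+\sum_{j<0}g_j$ and $g'=1+\sum_{j<0}g'_j$ over $S$, with $g_j,g_j'$ homogeneous of degree $j$, such that $g\varphi^\flat=\varphi_\gr g'$. We have $c_j=0$ unless $js\in\ZZ$. The equation therefore remains true if we discard all $g_j$ and $g'_j$ with $js\notin\ZZ$. Then
\[
\tilde g=1+\sum t^{-js}g_j,\qquad\tilde g'=1+\sum t^{-js}g'_j
\]
are invertible over $R[z]$, and differ from $1$ by terms of valuation at least $s$. Put $\varphi'=\tilde g\varphi\tilde g'^{-1}$. The rescaled matrix
\[
\sum_j\tau^j\varphi'_j=g\Bigl(\sum_j\tau^j\varphi_j\Bigr)g'^{-1}
\]
is integral and reduces to $\varphi_\gr$. This proves the claim.

We repeat this improvement as long as possible. Since $s$ lies in $\frac1{J!}\ZZ$, it can go on forever only if $v_0=0$. In that case the changes of basis converge $t$-adically, and the limit presentation has $s=\infty$.

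So either we reach one of the two final cases of Step 3, or we obtain a bubble for which $Q^\flat$ does not split. In the latter case we return to Step 1 with the module $Q'$.

\paragraph{Step 5: Termination.}
Suppose that this produces infinitely many bubbles. Let $V_i$ and $G_i$ be the objects of Step 1 at the $i$-th stage. Let $E_i$ be the sheaf on the $i$-th bubble, so that it restricts to $V_{i-1}$ on $D_+$ and to $V_i$ on $D_-$. Put $\lambda_i(k)=\sum_{j<k}\dim(G_i)_j$.

The module $Q^\flat$ of the $i$-th bubble has two filtrations. The filtration $F_\bullet$ by pole order along $D_+$ has associated graded $G_{i-1}$. The filtration $F^\bullet$ by vanishing order along $D_-$ has associated graded $G_i$. Hence
\[
\lambda_{i-1}(k)=\dim F_{k-1},\qquad\lambda_i(k)=\dim Q^\flat/F^k .
\]
For $k\gg0$, Serre vanishing and \eqref{eq_G} give
\[
F^k=R\Gamma\bigl(\Pi\setminus D_+,E_i(-kD_-)\bigr),\qquad Q^\flat/F_{k-1}=R\Gamma\bigl(E_i(\infty D_+)/E_i((k-1)D_+)\bigr).
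\]
So the complex $F^k\to Q^\flat/F_{k-1}$ computes the cohomology of $E_i((k-1)D_+-kD_-)$. It has the same kernel and cokernel as $F_{k-1}\to Q^\flat/F^k$. Therefore
\begin{equation}\label{eq_lambda}
\lambda_i(k)-\lambda_{i-1}(k)=\rho_{E_i}(k)\qquad(k\gg0).
\end{equation}

We claim that $\sum_ie(E_i)$ is finite. For $d=3$ this follows from \eqref{eq_energy}, since $\vartheta$ is bounded below. For $d=2$, let $\tilde\lambda_i$ be the polynomial which agrees with $\lambda_i$ for large $k$. By \eqref{eq_G}, it is obtained from the corresponding polynomial of $\Gamma_*(V_i)$ by subtracting a non-negative constant. Narrow bundles on a curve form a bounded family, so the latter polynomials form a finite set. Thus $\tilde\lambda_i(k_0)$ is bounded above. By \eqref{eq_lambda} and \eqref{eq_energy}, it increases by $e(E_i)$ at the $i$-th step. This proves the claim.

Energies are discrete and non-negative, so $e(E_i)=0$ for all large $i$. By Lemma \ref{lem_energy}, there is then a single vector bundle $U$ on $D$ with $E_i^{\vee\vee}\cong p^*U$ for all large $i$. For these $i$, the module $Q^\flat$ is a submodule of $\Gamma=\Gamma_*(U)$, and
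\[
F_{k-1}=Q^\flat\cap\Gamma_{<k},\qquad F^k=Q^\flat\cap\Gamma_{\ge k}.
\]
The map $F_{k-1}\to Q^\flat/F^k$ is therefore injective, so $\lambda_{i-1}(k)\le\lambda_i(k)$ for \emph{all} $k$. If equality held for all $k$, then $Q^\flat$ would be a graded submodule of $\Gamma$ and would split. Hence the $\lambda_i$ eventually form a strictly increasing sequence for the pointwise order.

Write $\Gamma$ as a quotient of a graded free $S$-module, and take the initial monomial submodules of the preimages of the $G_i\subset\Gamma$. Maclagan \cite{Mac} showed that there is no infinite antichain of monomial ideals. Combined with the Noetherian property and applied to each summand in turn, this implies that in any infinite sequence of monomial submodules some member contains a later one. So $\lambda_{i'}\le\lambda_i$ for some large $i<i'$, which is a contradiction.
\end{proof}

\subsection{Properness}

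\begin{thm}\label{thm_proper}
The morphisms $M(\nu)\to B$, $M_1(\nu)\to\Spec\CC$ and $M_2(\nu)\to\CW$ are proper.
\end{thm}
\begin{proof}
By Proposition \ref{prop_bdd} it suffices to check the valuative criteria. Over $b\ne0$ the stack $M(\nu)$ is a relative Gieseker moduli space. So we may assume that the closed point of $\Spec R$ lies over $0$.

\paragraph{Existence.}
We are given an admissible sheaf $E_K$ on a minimal expansion over $K$. For $M_2$ we are also given a family of narrow sheaves over $R$ which extends $E_K|_D$. We treat the irreducible components of the expansion from the outside in. On each of them we need an initial lattice for Proposition \ref{prop_bubble}.

\emph{Case 1: the component is $X_K$ or $Y_{1,K}$.} We take $(u_0,v_0)=(1,b)$. We need a lattice for which the special fiber on $Y_1\setminus D$ is $H$-stable.

Push $E_K$ forward to $\overline\CX_K$ and run Langton's algorithm \cite[Theorem 2.B.1]{HL} on $\overline\CX_R$, using the degree $\deg_H$. The special fiber is integral, and it is the union of $Y_1\setminus D$ and one point. The proof of termination uses three facts about the ambient space, all of which hold here. The degree is positive on effective divisors. Ascending chains of torsion-free sheaves which agree in codimension one are stationary. Compatible flat quotients over the rings $R/t^n$ algebraize, by Grothendieck's existence theorem.

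That proof shows that either the algorithm ends with a semistable special fiber, or there is an $R$-flat quotient with destabilizing special fiber. The second possibility contradicts the stability of $E_K$, where for $b\ne0$ we use Lemma \ref{lem_h}. By \eqref{eq_coprime}, the semistable special fiber is stable.

\emph{Case 2: the component is $Y_K$ with $Y=\Pi$ or $Y=Y_2$.} Let $D$ be its outer divisor, with local equation $y$. We already have a family $V$ of narrow sheaves over $R$ which extends $E_K|_D$.

Choose a coherent extension $E'\subset E_K$ on $Y_R$ whose image in $E_K|_D$ is $V$. Choose $c>0$ with $t^c(E'\cap yE_K)\subset yE'$. Let $Y'\to Y_R$ be the affine blowup obtained by adjoining $y'=y/t^c$. Up to the inner boundary of the generic fiber, it is the union of $D_R=\{y'=0\}$ and $P_{0,v_0}$. Here $v_0=t^c$ for $Y_2$ and $v_0=0$ for $\Pi$.

Let $E''=\CO_{Y'}\cdot E'\subset E_K$. Since $E'\cap yE_K\subset y'E''$, we have $E''/y'E''=V$. Thus $(y',t)$ is a regular sequence on $E''$, and the special fiber of $E''$ is torsion-free near $D$. We take the lattice of $E''$. Its saturated extension restricts to $V$ on $D_R$.

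In both cases Proposition \ref{prop_bubble} completes the component. It also provides the family $V$ for the next component, if there is one. Gluing gives an admissible family $E$ over $R$.

On each irreducible component of the total space, a line bundle which is trivial over $K$ comes from a vertical Cartier divisor. Such a divisor is a combination of the special fiber and of the $Z_i$ of the new double divisors. Hence $\det E\cong L_\ell$ for suitable new weights.

Finally we contract the trivial bubbles of the special fiber. The closure of each bubble of the generic fiber contains a nontrivial one, as we saw in the proof of Proposition \ref{prop_alg}. So the contraction does not change the generic fiber. On the special fiber, the derived pushforward of $E$ is the admissible sheaf glued from the remaining components. By base change, the pushforward of $E$ is a flat family with this special fiber. This is the required extension.

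\paragraph{Uniqueness.}
Let $E$ and $E'$ be two families over $R$ with an isomorphism $\psi$ over $K$. Pull them back to a common refinement. Let $k$ and $k'$ be the least integers for which $t^k\psi$ and $t^{k'}\psi^{-1}$ are regular. Both maps are then nonzero on the special fiber.

For $M$ and $M_1$, both are nonzero on $Y_1$ by Lemma \ref{lem_rigid}. By stability they are injective there. Their composite is $t^{k+k'}$, so $k+k'=0$ and $t^k\psi$ is an isomorphism.

For $M_2$, the restriction of $\psi$ to the boundary is an isomorphism over $R$ by assumption, so $k,k'\ge0$. By Lemma \ref{lem_rigid} both maps are nonzero on the boundary of the special fiber. Hence $k=k'=0$.

In all cases, each of the two original expansions is obtained from the refinement by contracting exactly the trivial bubbles. So they coincide, and the isomorphism descends.
\end{proof}

\subsection{Obstruction theories}

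Admissible families are perfect, so our stacks have standard derived enhancements \cite{STV}. One takes the corresponding open subset of the derived stack of perfect complexes, fixes the determinant up to a line bundle from the base, and rigidifies. The tangent complexes of $M/\FE$ and $M_i/\FE_i$ at $E$ are $R\Hom(E,E)_0[1]$, where the subscript denotes the trace-free part. That of $\CW$ at $V$ is $R\Hom(V,V)_0[1]$.

\begin{prop}\label{prop_qs}
After shrinking $B$, the morphisms $M(\nu)\to\FE$, $M_2\to\FE_2$ and $\ev_1:M_1\to\CW$ are quasi-smooth.
\end{prop}
\begin{proof}
As $\FE_1$ is smooth, we may replace $\ev_1$ by $M_1\to\CW\times\FE_1$. Its tangent complex is $R\Hom(E,E(-D))_0[1]$. In each case we must show that the groups $\Ext^i$ vanish for $i\ge3$. By Serre duality only the case $i=d=3$ needs an argument.

Let $\omega$ be the pullback of $\omega_{X_0}$. The dualizing sheaf of $X_0[n]$ is $\omega$, and that of $Y_i[n]$ is $\omega(-D)$. The section in Assumption \ref{assu} gives an injection $E\otimes\omega\to E$.

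For $M$ and $M_1$, the dual of the group in question is $\Hom(E,E\otimes\omega)_0\subset\Hom(E,E)_0$. It vanishes because $E$ is simple, by Lemma \ref{lem_rigid}. For $M_2$, the dual is contained in $\Hom(E,E(-D))$, which vanishes by the same lemma. The vanishing for $M(\nu)$ extends to nearby fibers by semicontinuity and properness.
\end{proof}

We obtain virtual classes on $M(\nu)$ and $M_2$ and a virtual pullback $\ev_1^!$, both in Chow groups and in Borel--Moore homology \cite{Man,Kha}. We use that virtual pullbacks are functorial and commute with proper pushforward. The connected components of $\CW$ are quotient stacks, so pushforward along the proper Deligne--Mumford morphism $\ev_2$ is defined by the usual finite-dimensional approximations.

Since $\FE$ is flat over $B$, the class $[M(\nu)]^{\vir}$ restricts on each fiber to the virtual pullback of $[\FE_b]$. For $b\ne0$ this is the usual virtual class of the moduli space with fixed determinant, which for threefolds is that of \cite{Tho}. This completes the proof of Theorem \ref{thm_A}.

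\section{The degeneration formula}

\subsection{Gluing of sheaves}

\begin{thm}\label{thm_cycle}
There is an equivalence of derived stacks
\[
M(\nu)\times_\FE\FE^\dagger\ \simeq\coprod_{\nu_1+\nu_2=\nu}M_1(\nu_1)\times_\CW M_2(\nu_2).
\]
Only finitely many terms are nonempty. The projection $\Gamma$ to $M_0(\nu)$ is finite, and
\[
[M_0(\nu)]^{\vir}=\sum_{\nu_1+\nu_2=\nu}\Gamma_*\ev_1^![M_2(\nu_2)]^{\vir}.
\]
\end{thm}
\begin{proof}
Cutting along the chosen double divisor defines a morphism from left to right. An admissible family is flat over the node. So it is the same as a pair of admissible families on the two sides with an isomorphism on $D$. Stability depends only on the outer side, and minimality is checked on each bubble. The condition on the determinant can be checked on the two sides, since $D$ is connected.

The morphism is therefore an equivalence of classical stacks, before and hence after rigidification. Let $E'$, $E''$, $V$ be the restrictions of $E$ to the two sides and to $D$. The triangle
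\begin{equation}\label{eq_MV}
R\Hom(E,E)_0\to R\Hom(E',E')_0\oplus R\Hom(E'',E'')_0\to R\Hom(V,V)_0
\end{equation}
shows that it is an isomorphism on tangent complexes over $\FE^\dagger$. So it is an equivalence.

The normalization $\FE^\dagger\to\FE_0$ is finite, which gives the two finiteness statements. It sends $[\FE^\dagger]$ to $[\FE_0]$. Applying virtual pullback along $M(\nu)\to\FE$, we see that $[M_0(\nu)]^{\vir}$ is the pushforward of the virtual class of the fiber product. The projection of the fiber product to $M_2$ is a base change of $\ev_1$. By functoriality its virtual class is $\sum\ev_1^![M_2(\nu_2)]^{\vir}$.
\end{proof}

Together with Theorem \ref{thm_proper} and Proposition \ref{prop_qs}, this proves Theorem \ref{thm_B}.

\subsection{Invariants}

We use the tautological classes of \cite[\S3.6]{Kuh}. A class $\gamma\in H^*(X_0)$ extends uniquely to the part of $\CX$ over a small disc. Let $\mathcal E$ be the universal sheaf and $\pi_!$ integration over the fibers of the universal expansion. We put
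\[
\ch_i(\gamma)=\pi_!\bigl(\ch_i(\mathcal E\otimes(\det\mathcal E)^{-1/r})\cup\gamma\bigr).
\]
Let $\Psi$ be an invertible multiplicative characteristic class, and let
\[
\Phi=\Psi\bigl(-R\Hom(\mathcal E,\mathcal E)_0\bigr)\exp\Bigl(\sum s_{i,\gamma}\ch_i(\gamma)\Bigr).
\]
Here $\gamma$ runs through a homogeneous basis, and the $s_{i,\gamma}$ are formal variables of the same parity as $\gamma$. Let $\Lambda$ be the coefficient ring of $\Phi$. The same formula defines $\Phi_1$ on $M_1$. We define $\Phi_2$ on $M_2$ in the same way, with $R\Hom(\mathcal E,\mathcal E(-D))_0$ in place of $R\Hom(\mathcal E,\mathcal E)_0$.

The relative invariant of $(Y_2,D)$ is a class on $\CW$, and that of $(Y_1,D)$ is a linear functional on such classes:
\begin{align*}
I_2(\nu_2)&=\ev_{2*}\bigl(\Phi_2\cap[M_2(\nu_2)]^{\vir}\bigr)\in H_*^{BM}(\CW,\Lambda),\\
\langle I_1(\nu_1),\xi\rangle&=\int_{M_1(\nu_1)}\Phi_1\cap\ev_1^!\xi .
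\end{align*}

\begin{thm}\label{thm_num}
For small $b\ne0$,
\[
\int_{[M_b(\nu)]^{\vir}}\Phi=\sum_{\nu_1+\nu_2=\nu}\langle I_1(\nu_1),I_2(\nu_2)\rangle .
\]
\end{thm}
\begin{proof}
By Theorem \ref{thm_A} we may compute the left side at $b=0$. Integration over a glued expansion is the sum of the integrations over its two sides, as in \cite[\S4.3]{Kuh}. Together with \eqref{eq_MV}, this gives $\Gamma^*\Phi=\Phi_1\Phi_2$. Now apply Theorem \ref{thm_cycle}, push forward to $M_1(\nu_1)$, and use that $\ev_1^!$ commutes with $\ev_{2*}$.
\end{proof}

\subsection{Application to Calabi--Yau threefolds}

\begin{proof}[Proof of Corollary \ref{cor_CY}]
The formula is Theorem \ref{thm_num} with $\Phi=1$. It remains to check Assumption \ref{assu} in the examples.

Take general forms $q_1,q_4,q_5$ on $\PP^4$ of the indicated degrees. The family $q_1q_4=bq_5$ has a projective small resolution $\CX$ with trivial relative canonical bundle, in which $Y_2$ is the quartic threefold and $Y_1$ is the blowup of $\PP^3$ along the curve $q_4=q_5=0$. The divisor $D$ is a quartic K3 surface and $N=\CO_D(1)$. As $\Pic(Y_2)$ is generated by $D$, condition b) holds.

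The group $\Pic(Y_1)$ is generated by $\CO(1)$ and $D$, and $D\cdot H^2=0$. So \eqref{eq_coprime} holds for $L=\CO(c)$ exactly when $\gcd(r,c)=1$. The type determines the Chern character on a quintic, and the invariants of all smooth quintics agree by \cite{Tho}.

For the other complete intersections, degenerate one of the equations to the product of a linear form and another form. The same argument applies, by the Lefschetz theorem.
\end{proof}

In this setting, Serre duality on $Y_2[n]$ gives $\chi(E,E(-D))=-\chi(E,E)$, and hence $\chi(V,V)=2\chi(E,E)$ for $V=E|_D$. The virtual dimension of $M_2$ is thus half that of $\CW$. Let $W\subset\CW$ be a component which is a projective moduli space of stable sheaves on a K3 surface. It is a holomorphic symplectic manifold. Its contribution to Corollary \ref{cor_CY} is a sum of intersection numbers of the half-dimensional classes $\ev_{1*}\ev_1^![W]$ and $\ev_{2*}[M_2]^{\vir}$. For example, if $r=2$ and $\Pic(D)=\ZZ N$, then all components of odd degree are of this kind, because two distinct integral slopes cannot both lie in the interval.

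\subsection{Application to smoothings of surfaces}

Let $d=2$, and write $X$ for a smooth fiber near $X_0$. Define
\[
Z_{X,L}(\Phi)=\sum_{c_2}q^{-\chi(E)}\int_{[M_X(r,L,c_2)]^{\vir}}\Phi .
\]
Define $Z_{Y_1,L(jD)}$ in the same way, using the classes $\gamma|_{Y_1}$ and the polarization $H-\varepsilon D$, with $\varepsilon$ small depending on $c_2$. Let $\mathbb D$ be the $\Lambda$-algebra of formal polynomials in the insertions $\ch_i(\iota_*\gamma)$, where $\gamma\in H^*(D)$ and $\iota:D\to Y_1$ is the inclusion.

\begin{thm}\label{thm_trans}
There are finitely many Laurent series $\alpha_j$ in a root of $q$, with coefficients in $\mathbb D$, such that
\[
Z_{X,L}(\Phi)=\sum_jZ_{Y_1,L(jD)}(\Phi\cdot\alpha_j).
\]
They depend only on $r$, $\beta$, $\Psi$, the pair $(Y_2,D)$, and the restrictions to $Y_2$ of $L$ and of the classes $\gamma$.
\end{thm}
\begin{proof}
The stack $\CW$ is smooth and of finite type, so we identify its Borel--Moore homology with its cohomology. Put
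\[
Z_i=\sum_{\nu_i}q^{-\nu_i(\CN^{k_0})}I_i(\nu_i).
\]
These are Laurent series in a root of $q$, by Proposition \ref{prop_bdd}. Since $\CN$ is trivial on $X$, Theorem \ref{thm_num} gives $Z_{X,L}(\Phi)=\langle Z_1,Z_2\rangle$.

Now consider the deformation of $Y_1$ to the normal cone of $D$. It is a simple degeneration with central fiber $Y_1\cup_{D_+}\Pi$, and its class $h$ is $H$. The strict transform $\mathcal D$ of $D\times\AA^1$ meets the central fiber in $D_-$, away from $Y_1$. We use the line bundle $L(j\mathcal D)$, pull the classes $\gamma$ back from $Y_1$, and realize the insertions $\alpha\in\mathbb D$ by classes supported on $\mathcal D$. The outer moduli stack and its insertions are then the same as before. So
\[
Z_{Y_1,L(jD)}(\Phi\cdot\alpha)=\langle Z_1,Z_\Pi^j(\alpha)\rangle,
\]
where $Z^j_\Pi(\alpha)$ is the series of $(\Pi,D_+)$ with the extra insertion $\alpha$.

By \eqref{eq_energy} and \eqref{eq_total}, the exponent of $q$ in $Z_\Pi^j$ is the sum of the energies of all components, including the last one, plus a constant $a_j$. The constant arises because $\CN$ restricts to $p^*N(D_-)$ on the last component, and the degree of the sheaf on $D_-$ depends only on $j$.

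Lemma \ref{lem_energy} requires no condition along $D_-$, so it applies to the last component too. Thus the total energy is non-negative. It vanishes only if there are no bubbles and the sheaf is $p^*V$ with $V\in\CW_j$. Pullback preserves $\Ext$ groups, so this part of the moduli stack is $\CW_j$ with its fundamental class. On it we have $\Phi_2=1$. Hence
\[
Z_\Pi^j(\alpha)=q^{a_j}\bigl(\alpha|_{\CW_j}+\text{higher powers of }q\bigr),
\]
where $\alpha|_{\CW_j}$ is a polynomial in the K\"unneth components of the Chern character of the universal bundle on $D\times\CW_j$.

By Atiyah and Bott \cite{AB}, these components generate the cohomology of the stack of all bundles on $D$ with fixed determinant, and that cohomology surjects onto the cohomology of every open union of Harder--Narasimhan strata. So $\alpha\mapsto\alpha|_{\CW_j}$ is surjective. We can therefore solve the equation
\[
Z_2=\sum_jZ_\Pi^j(\alpha_j)
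\]
order by order in $q$, where $j$ runs over the finitely many indices with $\CW_j\ne\emptyset$. This equation does not involve $Y_1$. Pairing it with $Z_1$ proves the theorem.
\end{proof}

\begin{thebibliography}{ACFW}
\bibitem[ACFW]{ACFW} D. Abramovich, C. Cadman, B. Fantechi, J. Wise, \emph{Expanded degenerations and pairs}, Comm. Algebra 41 (2013).
\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner, J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[Art]{Art} M. Artin, \emph{Algebraization of formal moduli II: Existence of modifications}, Ann. of Math. 91 (1970).
\bibitem[AB]{AB} M. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem[BS]{BS} S. Bando, Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and Analysis on Complex Manifolds, World Scientific, 1994.
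\bibitem[Cal]{Cal} D. Calaque, \emph{Lagrangian structures on mapping stacks and semi-classical TFTs}, Contemp. Math. 643 (2015).
\bibitem[Che]{Che} X. Chen, \emph{Bubbling of rank two bundles over surfaces}, arXiv:2506.09614.
\bibitem[CS]{CS} X. Chen, S. Sun, \emph{Algebraic tangent cones of reflexive sheaves}, Int. Math. Res. Not. (2020), arXiv:1808.02172.
\bibitem[Don]{Don} S. Donaldson, \emph{Floer homology and algebraic geometry}, in: Vector Bundles in Algebraic Geometry, London Math. Soc. Lecture Note Ser. 208, 1995.
\bibitem[DT]{DT} S. Donaldson, R. Thomas, \emph{Gauge theory in higher dimensions}, in: The Geometric Universe, Oxford Univ. Press, 1998.
\bibitem[FS]{FS} R. Fintushel, R. Stern, \emph{Rational blowdowns of smooth 4-manifolds}, J. Differential Geom. 46 (1997).
\bibitem[GL]{GL} D. Gieseker, J. Li, \emph{Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces}, J. Differential Geom. 40 (1994).
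\bibitem[Hir]{Hir} H. Hironaka, \emph{Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[Kha]{Kha} A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.
\bibitem[KS]{KS} J. Kryczka, A. Sheshmani, \emph{Degeneration of derived Quot schemes, Lagrangian foliations, and categorical Donaldson--Thomas invariants}, arXiv:2510.20325.
\bibitem[Kuh]{Kuh} N. Kuhn, \emph{Degeneration of sheaves on fibered surfaces}, arXiv:2305.19984.
\bibitem[KT]{KT} N. Kuhn, Y. Tanaka, \emph{A blowup formula for virtual enumerative invariants on projective surfaces}, arXiv:2107.08155.
\bibitem[Lan]{Lan} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Li]{Li} J. Li, \emph{Stable morphisms to singular schemes and relative stable morphisms}, J. Differential Geom. 57 (2001).
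\bibitem[LW]{LW} J. Li, B. Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).
\bibitem[Mac]{Mac} D. Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. 129 (2001).
\bibitem[Man]{Man} C. Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).
\bibitem[MR]{MR} D. Maulik, D. Ranganathan, \emph{Logarithmic Donaldson--Thomas theory}, Forum Math. Pi 12 (2024).
\bibitem[STV]{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem[She]{She} A. Sheshmani, \emph{Surface sheaves on Calabi--Yau threefolds I. Expanded degenerations and virtual gluing}, arXiv:2611.26207.
\bibitem[Sun]{Sun} S. Sun, \emph{Bubbling of K\"ahler--Einstein metrics}, arXiv:2303.11309.
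\bibitem[Tho]{Tho} R. Thomas, \emph{A holomorphic Casson invariant for Calabi--Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. 54 (2000).
\end{thebibliography}

\end{document}
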